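# The Clifford torus is the only orientable Hamiltonian stable minimal Lagrangian surface in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable minimal Lagrangian surface immersed in $\mathbb{CP}^2$ is Hamiltonian stable only if it is the Clifford torus. This was known in genus at most four. The proof builds test maps from the $\mathrm{SU}(3)$ frame of the horizontal lift and shows that their second variation is minus a sum of squares. We apply the result to stable special Lagrangian cones, and we also give the corresponding classification in $S^2\times S^2$.

## 1. Introduction

All surfaces are connected. Give $\mathbb{CP}^2$ the metric of holomorphic sectional curvature $4$, so that $\mathrm{Ric}=6g$.

A closed minimal Lagrangian immersion $f:\Sigma\to\mathbb{CP}^2$ is *Hamiltonian stable* if the second variation of area is nonnegative on all normal fields $J\nabla h$ with $h\in C^\infty(\Sigma)$. By Oh [O], in a Kähler–Einstein manifold this holds exactly when the first positive Laplace eigenvalue $\lambda_1(\Sigma)$ is at least the Einstein constant. Here the condition is $\lambda_1\ge 6$. It is satisfied by $\mathbb{RP}^2$ and by the Clifford torus
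$$T_{\rm Cl}=\{[z]:|z_1|=|z_2|=|z_3|\}.$$
The classification of Hamiltonian stable minimal Lagrangians has been studied since Oh's work; see the problem posed in [MO].

### Previous results

- Urbano [U1] proved that $T_{\rm Cl}$ is the only Hamiltonian stable minimal Lagrangian *torus*. Haskins [H] gave another proof.
- Urbano [U2] proved that $T_{\rm Cl}$ is the only orientable example of genus $g\le4$. He also proved that $\mathbb{RP}^2$ is the only nonorientable example with $\chi\ge-1$. For genus $g\ge2$ his method gives $\lambda_1<2(1+\lfloor (g+1)/2\rfloor)$, which does not decide stability when $g\ge5$.
- Recently, Luo, Ma and Yin [LMY] characterized $T_{\rm Cl}$ among *embedded* orientable minimal Lagrangian surfaces. Wang, Xie and Zhao [WXZ] characterized it as the Lagrangian torus of least Willmore-type energy. These results do not cover higher genus: an orientable Lagrangian surface of genus $g\geq2$ in $\mathbb{CP}^2$ is never embedded.

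Immersed minimal Lagrangian surfaces of arbitrarily large genus exist [HK, HPO]. To my knowledge, the classification was open in every genus $g\ge5$.

### New results

**Theorem 1.** *Let $f:\Sigma\to\mathbb{CP}^2$ be a minimal Lagrangian immersion of a closed orientable surface of any genus. Then $\lambda_1(\Sigma)<6$, unless $f$ is an embedding onto a torus congruent to $T_{\rm Cl}$. Hence the Clifford torus is the only closed orientable Hamiltonian stable minimal Lagrangian surface in $\mathbb{CP}^2$.*

The Morse index of $f$ is $2g$ plus twice the number of eigenvalues in $(0,6)$ [U2, (2.3)]. So every such surface other than $T_{\rm Cl}$ has index at least $2g+2$. Together with [LMY], Theorem 1 also shows that a closed orientable minimal Lagrangian surface in $\mathbb{CP}^2$ is Hamiltonian stable if and only if it is embedded.

A special Lagrangian cone in $\mathbb C^3$ with smooth embedded link $L\subset S^5$ is *Legendrian stable* if $L$ has exactly six eigenvalues in $(0,6)$, counted with multiplicity. Singular cones that are stable in Joyce's sense have this property. Haskins [H] proved that the Harvey–Lawson cone, the cone over the horizontal lift of $T_{\rm Cl}$, is the only Legendrian stable cone over a torus. We obtain the following in all genera.

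**Corollary 2.** *Let $\mathcal C\subset\mathbb C^3$ be a nonflat special Lagrangian cone with smooth connected link. Suppose $e^{i\theta}\mathcal C=\mathcal C$ for some $e^{i\theta}\neq1$. If $\mathcal C$ is Legendrian stable, then it is unitarily congruent to the Harvey–Lawson cone.*

For completeness we also treat $S^2\times S^2$, where the following was known in genus at most two [CU].

**Theorem 3.** *Every closed orientable Hamiltonian stable minimal Lagrangian surface immersed in a product of two equal round spheres is embedded and totally geodesic. It is either the graph of an isometry or a product of two great circles.*

The nonorientable case, and cones with no scalar symmetry, are not settled here.

### Method

We use the same frame as Ma, Mironov and Zuo [MMZ]. They regard the horizontal lift $z$ of a Lagrangian torus as a Bloch solution of a Schrödinger equation and complete it to an $\mathrm{SU}(3)$ frame. In the minimal case, they read off solutions of $\Delta s=-6s$ from the frame equations of a deformation.

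Their Novikov–Veselov deformations use flat coordinates, but the frame exists in every genus. The Bloch multipliers of $z$ are cube roots of unity, so *cubic* expressions in the frame are globally defined. We use them as test functions for $\Delta+6$.

The basic test map is $z\otimes z\otimes z$. Its second variation is zero, but its mean need not be. Proposition 6 provides corrections that remove the mean without increasing the second variation. Balancing test maps goes back to Hersch, and our linear form of it resembles the argument of do Carmo, Ritoré and Ros [CRR]. Theorem 3 is a direct adaptation of their argument.

## 2. The frame and cubic forms

Fix an orientation of $\Sigma$. Indices $a,b,c,d\in\{1,2\}$ refer to an oriented orthonormal frame, and repeated indices are summed. We use $\Delta=\operatorname{div}\nabla$. For complex tensors, $\langle X,Y\rangle=\operatorname{Re}\sum X_{\cdots}\overline{Y_{\cdots}}$.

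### 2.1. The frame

Since $f$ is Lagrangian, it has local horizontal lifts $z$ to $S^5\subset\mathbb C^3$, unique up to a constant phase. Put $e_a=\nabla_az$. Then $(z,e_1,e_2)$ is a unitary frame, and
$$\nabla_de_b=-\delta_{db}z+iC_{dbc}e_c.\tag{1}$$
Here $C(X,Y,Z)=g(\mathrm{II}(X,Y),JZ)$ is real and totally symmetric. It is trace-free by minimality. In particular $\Delta z=-2z$, which is the Schrödinger equation of [MMZ] in the minimal case.

The Gauss equation and the algebra of trace-free cubic forms in two dimensions give
$$K=1-\tfrac12|C|^2,\qquad C_{abc}C_{abd}=\tfrac12|C|^2\delta_{cd}.\tag{2}$$

By (1), the logarithmic derivative of $\det(z,e_1,e_2)$ is $iC_{daa}=0$. We choose the phase so that $\det(z,e_1,e_2)=1$. The lift is then determined up to a cube root of unity.

### 2.2. A connection and an involution

Define a connection $D$ on complex $1$-forms by
$$D_du_b=\nabla_du_b-iC_{dbc}u_c,$$
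and extend it to complex covariant tensors by the Leibniz rule. Equation (1) becomes $D_de_b=-\delta_{db}z$. The matrices $C_d=(C_{dbc})$ are real, symmetric and trace-free. Thus $iC_d\in\mathfrak{su}(2)$, and $D$ preserves $\langle\ ,\ \rangle$.

Let $X$ be a tensor of rank one more than $Y$, and write $X_d$ for $X$ with first index fixed to be $d$. Then
$$\operatorname{div}\big(\langle X_d,Y\rangle\big)=\langle D_dX_d,Y\rangle+\langle X_d,D_dY\rangle.\tag{3}$$
Indeed, $D$ and $\nabla$ agree on the contracted index because $C_{ddc}=0$.

For a complex symmetric $2\times2$ matrix $X$, put
$$X^\#=\varepsilon\bar X\varepsilon^{T}=(\operatorname{tr}\bar X)I-\bar X,\qquad X^\pm=\tfrac12(X\pm X^\#),\qquad \varepsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
The map $\#$ is a real-linear isometric involution, so $X=X^++X^-$ is an orthogonal decomposition. If $X^\circ$ denotes the trace-free part of $X$, then
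$$X^-=\operatorname{Re}X^\circ+\tfrac i2(\operatorname{Im}\operatorname{tr}X)I.\tag{4}$$

We have $D_dX=\nabla_dX-i(C_dX+XC_d)$ and $\varepsilon C_d\varepsilon^T=-C_d$. Therefore
$$D_d(X^\#)=(D_dX)^\#.\tag{5}$$

### 2.3. Maps into the space of cubic forms

Let $\mathcal V\cong\mathbb C^{10}$ be the space of symmetric complex trilinear forms on $\mathbb C^3$, with the tensor norm. A map $U:\Sigma\to\mathcal V$ has components
$$u=U(z,z,z),\quad u_b=U(z,z,e_b),\quad u_{bc}=U(z,e_b,e_c),\quad u_{abc}=U(e_a,e_b,e_c).$$
These do not change when $z$ is multiplied by a cube root of unity. They are therefore globally defined symmetric tensors on $\Sigma$. Conversely, any four such tensors define a map $U=[u,u_b,u_{bc},u_{abc}]$, and
$$|U|^2=|u|^2+3\sum|u_b|^2+3\sum|u_{bc}|^2+\sum|u_{abc}|^2.\tag{6}$$

For a symmetric matrix $X$, write
$$(\delta_d\odot X)_{abc}=\delta_{da}X_{bc}+\delta_{db}X_{ac}+\delta_{dc}X_{ab}.$$
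Expanding gives $\sum_d|\delta_d\odot X|^2=12|X|^2$. By (1) and the Leibniz rule, the ordinary derivative of the vector-valued map $U$ is
$$
\begin{aligned}
\partial_dU=\big[\ &\partial_du-3u_d,\quad D_du_b-2u_{db}+\delta_{db}u,\\
&D_du_{bc}-u_{dbc}+\delta_{db}u_c+\delta_{dc}u_b,\quad D_du_{abc}+(\delta_d\odot u_{\cdot\cdot})_{abc}\ \big].
\end{aligned}\tag{7}
$$

Now let $A\in\mathcal V$ be *constant*, with components $A=[\alpha,p,S,T]$. Put
$$\sigma=\operatorname{tr}S,\qquad r_c=T_{ddc},\qquad (T_d)_{bc}=T_{dbc},\qquad (N_d)_{bc}=\delta_{db}p_c+\delta_{dc}p_b.$$
Since $\partial_dA=0$, formula (7) gives
$$\nabla\alpha=3p,\qquad D_dp_b=2S_{db}-\alpha\delta_{db},\qquad D_dS=T_d-N_d,\qquad D_dT=-\delta_d\odot S.\tag{8}$$
Taking traces yields
$$\operatorname{div}p=2\sigma-2\alpha,\qquad D_dS_{dc}=r_c-3p_c,\qquad D_dS^\#_{dc}=\bar p_c,\qquad D_dT_{dbc}=-4S_{bc}.\tag{9}$$
For the third identity, (5) shows that $D_dS^\#_{dc}$ is the conjugate of $(r_c-2p_c)-(r_c-3p_c)$.

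Primes will denote real and imaginary parts:
$$\alpha=\alpha'+i\alpha'',\qquad \sigma=\sigma'+i\sigma'',\qquad p=p'+ip''.$$
Using $\langle X^\#,Y\rangle=\operatorname{Re}(\operatorname{tr}X\operatorname{tr}Y-X_{bc}Y_{bc})$ and summing over $d$, we find
$$\langle T_d,N_d\rangle=2\langle r,p\rangle,\qquad \langle T_d^\#,N_d\rangle=0,$$
$$\langle N_d,N_d\rangle=6|p|^2,\qquad \langle N_d^\#,N_d\rangle=-2|p'|^2+2|p''|^2.$$
Consequently
$$\langle T_d^\pm,N_d\rangle=\langle r,p\rangle,\qquad \sum_d|N_d^-|^2=4|p'|^2+2|p''|^2.\tag{10}$$

## 3. The test maps

For maps $U,V:\Sigma\to\mathcal V$, set
$$Q(U,V)=\int_\Sigma\big(\langle dU,dV\rangle-6\langle U,V\rangle\big),\qquad Q(U)=Q(U,U).$$
Define
$$\Phi=[1,0,0,0],\qquad Z_A=[\alpha,\ p,\ 2S^-,\ 2T]\quad\text{for } A=[\alpha,p,S,T]\in\mathcal V.$$
The assignment $A\mapsto Z_A$ is real-linear. Nothing in this section assumes stability.

**Lemma 4.**

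(a) *$Q(\Phi)=0$, and $Q(\Phi,Z_A)=0$ for every $A$. Moreover, $\Delta\Phi+6\Phi$ vanishes nowhere.*

(b) *There is a unique $A\in\mathcal V$ with $\int Z_A=\int\Phi$.*

*Proof.* (a) Fix $v\in\mathbb C^3$ and write $v=v_0z+v_ae_a$. Then $\Phi(v,v,v)=v_0^3$, $\nabla_av_0=v_a$ and $\Delta v_0=-2v_0$. Hence
$$(\Delta+6)v_0^3=6v_0(v_1^2+v_2^2).$$
By polarization,
$$\Delta\Phi+6\Phi=[0,0,2I,0].$$
Integrating by parts gives $Q(\Phi,U)=-6\int\operatorname{Re}u_{bb}$. This vanishes for $U=\Phi$. By (4), it also vanishes for $U=Z_A$.

(b) By (6),
$$\Big\langle\int Z_A,\ A\Big\rangle=\int\big(|\alpha|^2+3|p|^2+6|S^-|^2+2|T|^2\big).$$
If $\int Z_A=0$, then $\alpha$, $p$ and $T$ vanish identically. The second equation of (8) then gives $S=0$, so $A=0$. Thus the real-linear endomorphism $A\mapsto\int Z_A$ of $\mathcal V$ is injective, and hence bijective. ∎

For a fixed $A$, abbreviate
$$x'=\int(\alpha')^2,\quad x''=\int(\alpha'')^2,\quad y'=\int|p'|^2,\quad y''=\int|p''|^2,$$
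$$s_\pm=\int|S^\pm|^2,\qquad t_\pm=\int\sum_d|T_d^\pm|^2,\qquad k=\int\langle r,p\rangle.$$

**Lemma 5.** *The following identities hold:*
$$\int\sigma'\alpha'=x'-\tfrac32y',\qquad \int\sigma''\alpha''=x''-\tfrac32y'',\tag{11}$$
$$t_\pm=4s_\pm+k,\tag{12}$$
$$s_+=s_-+\tfrac12(x'-x'')-\tfrac54(y'-y''),\tag{13}$$
$$k=-4s_-+2x''+4y'-y''.\tag{14}$$

*Proof.* We compute divergences using (3), (5) and (8)–(10), and integrate them over $\Sigma$.

First,
$$\operatorname{div}(\alpha'p')=3|p'|^2+2\sigma'\alpha'-2(\alpha')^2,$$
and the same holds with double primes. This gives (11).

Second,
$$\operatorname{div}\langle T_d,S^\pm\rangle=-4|S^\pm|^2+\sum_d|T_d^\pm|^2-\langle r,p\rangle.$$
This gives (12).

Third,
$$\operatorname{div}\langle S_d^\#,p\rangle=|p'|^2-|p''|^2+2|S^+|^2-2|S^-|^2-\sigma'\alpha'+\sigma''\alpha''.$$
Together with (11), this gives (13).

Finally,
$$\operatorname{div}\langle S_d,p\rangle=\langle r,p\rangle-3|p|^2+2|S|^2-\sigma'\alpha'-\sigma''\alpha''.$$
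With (11), this gives
$$k=x'+x''+\tfrac32(y'+y'')-2s_+-2s_-.$$
Substituting (13) gives (14). ∎

**Proposition 6.** *On every closed oriented minimal Lagrangian surface in $\mathbb{CP}^2$, and for every $A\in\mathcal V$,*
$$Q(Z_A)=-\int_\Sigma\Big(18\sum_d\big|T_d^-+\tfrac12N_d^-\big|^2+24\,\big|S^-+\tfrac i2\alpha''I\big|^2+45\,|p'|^2\Big).\tag{15}$$

*Proof.* We have $Z_A=A+[0,0,-S^\#,T]$, and $A$ is constant. By (7), (5) and (8),
$$\partial_dZ_A=\big[\,0,\ \ 2S^\#_{db},\ \ -(T_d-N_d)^\#-T_d,\ \ -2\,\delta_d\odot S^+\,\big].$$
The third entry equals $-(2T_d^+-N_d)^\#$. By (6) and (10),
$$
\begin{aligned}
|dZ_A|^2&=12|S|^2+3\sum_d|2T_d^+-N_d|^2+48|S^+|^2\\
&=60|S^+|^2+12|S^-|^2+12\sum_d|T_d^+|^2-12\langle r,p\rangle+18|p|^2.
\end{aligned}
$$
Also
$$|Z_A|^2=|\alpha|^2+3|p|^2+12|S^-|^2+4|T|^2.$$
We now use (12), followed by (13) and (14):
$$
\begin{aligned}
Q(Z_A)&=60s_+-60s_--12t_+-24t_--12k-6x'-6x''\\
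&=12s_+-156s_--48k-6x'-6x''\\
&=48s_--108x''-207y'+63y''.
\end{aligned}\tag{16}
$$

For the right side of (15), equations (10), (12) and (14) give
$$
\begin{aligned}
\int\sum_d\big|T_d^-+\tfrac12N_d^-\big|^2&=t_-+k+y'+\tfrac12y''\\
&=-4s_-+4x''+9y'-\tfrac32y''.
\end{aligned}
$$
Equations (4) and (11) give
$$
\begin{aligned}
\int\big|S^-+\tfrac i2\alpha''I\big|^2&=s_-+\int\sigma''\alpha''+\tfrac12x''\\
&=s_-+\tfrac32x''-\tfrac32y''.
\end{aligned}
$$
Add $18$ times the first expression, $24$ times the second, and $45y'$. The sum is
$$-48s_-+108x''+207y'-63y'',$$
which is the negative of (16). ∎

## 4. Proof of Theorem 1

Assume $\lambda_1(\Sigma)\ge6$. If $C\equiv0$, then $K\equiv1$. Being orientable, $\Sigma$ is then the unit sphere, which has $\lambda_1=2$. So the open set $\Omega=\{C\ne0\}$ is nonempty.

**Step 1. The squares in (15) vanish.** Take $A$ from Lemma 4(b), and set $\Psi=\Phi-Z_A$. Each real coordinate of $\Psi$ has mean zero. Hence $Q(\Psi)\ge0$, with equality only if $\Delta\Psi=-6\Psi$.

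By Lemma 4(a) and Proposition 6, $Q(\Psi)=Q(Z_A)\le0$. Therefore $\Delta\Psi=-6\Psi$, and the integrand in (15) vanishes identically.

Since $\Delta\Phi\neq-6\Phi$, we have $A\ne0$. By (4), the vanishing of the last two squares in (15) means
$$p'=0,\qquad \operatorname{Re}S^\circ=0,\qquad \sigma''=-\alpha''.\tag{17}$$

**Step 2. The tensor $C$ is parallel.** Since $\nabla\alpha'=3p'=0$, the function $\alpha'$ is a constant, say $\mu$. The real part of $\operatorname{div}p=2\sigma-2\alpha$ gives $\sigma'=\mu$. Hence $\operatorname{Re}S=\frac\mu2I$.

The real part of $D_dp_b=2S_{db}-\alpha\delta_{db}$ now reads
$$C_{dbc}\,p_c''=0.$$
By (2), $p=0$ on $\Omega$.

On $\Omega$, equation (8) therefore gives $2S=\alpha I$, so $\sigma=\alpha$. With (17), this forces $\alpha''=0$. Thus $S=\frac\mu2I$ and $T_d=D_dS=-i\mu C_d$ on $\Omega$. In other words,
$$A=\big[\mu,\ 0,\ \tfrac\mu2I,\ -i\mu C\big],\qquad |A|^2=\mu^2\big(\tfrac52+|C|^2\big)\qquad\text{on }\Omega.$$

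Since $A$ is a nonzero constant, $\mu\ne0$ and $|C|$ has a single positive value on $\Omega$. So $\Omega$ is also closed, and $\Omega=\Sigma$.

Consider the last equation of (8), $D_dT=-\delta_d\odot S$. Its right side is real. Since $T$ is purely imaginary, $D_dT-\nabla_dT$ is real too. Taking imaginary parts gives $\nabla C=0$.

**Step 3. The map $f$ covers the Clifford torus.** At each point, $C(v,v,v)$ attains its maximum on the unit circle at exactly three vectors. Since $C$ is parallel, these form local parallel vector fields. Thus $\Sigma$ is flat, and $|C|^2=2$ by (2).

On the universal cover $\mathbb R^2$, choose Euclidean coordinates in which
$$C_{111}=-C_{122}=1/\sqrt2,\qquad C_{112}=C_{222}=0.$$
Then (1) is a linear system with constant coefficients. It determines $z$ from the unitary frame at one point. One solution is
$$z(w)=\tfrac1{\sqrt3}\big(e^{i\xi_1\cdot w},e^{i\xi_2\cdot w},e^{i\xi_3\cdot w}\big),\qquad \xi_1=(\sqrt2,0),\quad \xi_{2,3}=\Big(-\tfrac1{\sqrt2},\pm\sqrt{\tfrac32}\Big).$$

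So, after a unitary transformation, $f$ is a Riemannian covering
$$\mathbb R^2/\Gamma\longrightarrow\mathbb R^2/\Lambda=T_{\rm Cl}.$$
The dual lattice $\Lambda^*=\{\xi:\xi\cdot\Lambda\subset2\pi\mathbb Z\}$ is generated by $\xi_1-\xi_2$ and $\xi_1-\xi_3$. It is hexagonal, with shortest vectors of length $\sqrt6$. In particular, $\lambda_1(T_{\rm Cl})=6$.

**Step 4. The covering is trivial.** Every point of the plane lies within distance $\sqrt2$ of $\Lambda^*$. Suppose $\Gamma\ne\Lambda$, and choose $\xi\in\Gamma^*\setminus\Lambda^*$. After subtracting a vector of $\Lambda^*$, we may assume $0<|\xi|^2\le2$. The eigenfunction $e^{i\xi\cdot w}$ then gives $\lambda_1(\Sigma)\le2$, a contradiction.

Hence $f$ is an embedding onto $T_{\rm Cl}$. ∎

## 5. Proof of Corollary 2

Let $z:L\to S^5$ be the link, oriented so that $\det(z,e_1,e_2)=1$. Equation (1) holds on $L$. The six real coordinate functions are eigenfunctions with eigenvalue $2$.

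These functions are linearly independent. Otherwise $F=\sum z_j\bar v_j$ is real on $L$ for some unit vector $v$. The imaginary part of (1) then gives $C_{dbc}\nabla_cF=0$. Since $|\nabla F|^2=1-F^2$, equation (2) gives $C=0$ away from the points $z=\pm v$. By continuity $C\equiv0$, and the cone is flat, contrary to assumption.

By Legendrian stability, the linear functions therefore span all eigenspaces with eigenvalue in $(0,6)$.

The equality $e^{i\theta}L=L$ forces $e^{3i\theta}=\pm1$. So $L$ is invariant under $\zeta=e^{2\pi i/3}$ or under $-1$.

*Suppose $\zeta L=L$.* Multiplication by $\zeta$ acts freely and preserves orientation. The quotient $\Sigma=L/\mathbb Z_3$ is a closed oriented minimal Lagrangian surface immersed in $\mathbb{CP}^2$. No nonzero linear function is $\zeta$-invariant, so $\lambda_1(\Sigma)\ge6$. By Theorem 1, $\Sigma$ is the Clifford torus and $L$ is its horizontal lift.

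*Suppose $-L=L$.* Let $m$ be the mean of the symmetric matrix $zz^T$. The entries of $zz^T-m$ are even and have mean zero. They are therefore orthogonal to all eigenfunctions with eigenvalue below $6$. Since $|zz^T|^2=1$ and $|d(zz^T)|^2=4$, we obtain
$$4\ge6(1-|m|^2),\qquad\text{that is,}\qquad |m|^2\ge\tfrac13.$$

By the Takagi factorization, we may choose unitary coordinates in which $m=\operatorname{diag}(m_1,m_2,m_3)$ with $m_j\ge0$. Since $\Delta|z_j|^2=2-6|z_j|^2$, the mean of $|z_j|^2$ is $\frac13$. Thus $m_j\le\frac13$, with equality only if $z_j$ is real on $L$.

The bound $|m|^2\ge\frac13$ forces equality for every $j$. This contradicts the linear independence of the coordinates, so this case does not occur. ∎

## 6. Proof of Theorem 3

We use the test maps of [CRR], applied to a local lift whose components need not be immersions.

**The frame.** Identify $S^2\times S^2$ with the Grassmannian of oriented planes in $\mathbb R^4$. This is the quotient of
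$$\{z=u+iv:\ u,v\in\mathbb R^4\text{ orthonormal}\}\subset\mathbb C^4$$
by unit scalars. In the quotient metric both factors have radius $1/\sqrt2$, so Hamiltonian stability means $\lambda_1\ge2$. The horizontal space at $z$ is $E\otimes\mathbb C$, where $E=\{u,v\}^\perp$.

An oriented minimal Lagrangian surface has local horizontal lifts $z$. The vectors $e_a=\nabla_az$ form a unitary basis of $E\otimes\mathbb C$. With the dot denoting the complex bilinear product,
$$\nabla_ae_b=-\tfrac12\delta_{ab}z-\tfrac12(e_a\cdot e_b)\bar z+iC_{abc}e_c,$$
where $C$ is again real, symmetric and trace-free.

It follows that $\det(u,v,e_1,e_2)$ is constant. Replacing $z$ by $e^{i\theta}z$ multiplies it by $e^{2i\theta}$. We normalize it to be $1$, which determines $z$ up to sign.

In an oriented orthonormal basis $f_1,f_2$ of $E$, the matrix of $(e_1,e_2)$ lies in $\mathrm{SU}(2)$. By the Euler angle decomposition, at any point we can rotate both bases so that
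$$e_1=e^{i\varphi}f_1,\qquad e_2=e^{-i\varphi}f_2.$$
The function $\kappa=\frac12e_a\cdot e_a=\cos2\varphi$ is globally defined, and
$$\Delta u=-(1+\kappa)u,\qquad \Delta v=-(1-\kappa)v.$$

**The test maps.** For $\mathbf a,\mathbf b\in\mathbb R^4$, define
$$\psi_{\mathbf a}=(\mathbf a\cdot u)u+(\mathbf a\cdot v)v,\qquad \omega_{\mathbf b}=(\mathbf b\cdot u)v.$$
These are even in $z$, so they are globally defined. With $\mathbf a^E$ denoting the projection to $E$,
$$(\Delta+2)\psi_{\mathbf a}=-2\kappa\big((\mathbf a\cdot u)u-(\mathbf a\cdot v)v\big)+2\mathbf a^E,\tag{18}$$
$$(\Delta+2)\omega_{\mathbf b}=\sin2\varphi\,\big((\mathbf b\cdot f_1)f_1-(\mathbf b\cdot f_2)f_2\big).\tag{19}$$

Let $q(U)=\int(|dU|^2-2|U|^2)$. The right side of (19) lies in $E$, so it is orthogonal to both test maps. Hence
$$q(\psi_{\mathbf a}+\omega_{\mathbf b})=2\int\kappa\big((\mathbf a\cdot u)^2-(\mathbf a\cdot v)^2\big).\tag{20}$$
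Now assume $\lambda_1\ge2$.

*Case 1: $\int\omega_{\mathbf b}=0$ for some $\mathbf b\neq0$.* By (20), $q(\omega_{\mathbf b})=0$. So $\omega_{\mathbf b}$ is an eigenfunction, and (19) vanishes.

On the open set $\{|\kappa|<1\}$ we then have $\mathbf b\perp E$. There $\mathbf b=c_1u+c_2v$, with $c_1,c_2$ locally constant because $du$ and $dv$ take values in $E$. Differentiating gives
$$c_1\cos\varphi\pm c_2\sin\varphi=0$$
for both signs. This forces $\mathbf b=0$, so the set is empty.

Therefore $\kappa\equiv\pm1$, and one of $u,v$ is locally constant. The surface covers the sphere of oriented planes containing a fixed line, and so is embedded as that sphere. This sphere is totally geodesic and is the graph of an isometry between the two factors.

*Case 2: the map $\mathbf b\mapsto\int\omega_{\mathbf b}$ is invertible.* For each $\mathbf a$ in an orthonormal basis of $\mathbb R^4$, choose $\mathbf b$ so that $\psi_{\mathbf a}+\omega_{\mathbf b}$ has mean zero.

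The four numbers (20) are nonnegative and sum to zero. So each of the four maps is annihilated by $\Delta+2$. The $u$-components of (18) and (19) then give $\kappa\equiv0$.

Thus $u$ is locally an immersion into $S^3$ with unit normal $v$ and principal curvatures $\pm1$. Its image is a piece of the Clifford torus of $S^3$, whose Gauss image $u\wedge v$ is a product of great circles. So $\Sigma$ covers such a product.

The dual lattice of this product is square with side $\sqrt2$. Every point of the plane lies within distance $1$ of it. As in Step 4 of Section 4, a nontrivial covering would have $\lambda_1\le1$. Hence the covering is trivial. ∎
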